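# Lê's conjecture in all dimensions, and equisingularity along one-dimensional singular loci

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the image of an injective holomorphic germ $(\mathbb C^d,0)\to(\mathbb C^{d+1},0)$ is an equisingular family of plane branches. This is Lê's conjecture in every dimension. The main tool is a local Bogomolov inequality for deformations of plane curve singularities. We also prove Bobadilla's conjecture on one-dimensional critical loci. From it we deduce that topologically trivial families of hypersurfaces with singular locus of dimension at most one are equimultiple.

## 1. Introduction

Eyral and Oka [EO] give conditions on the Newton boundary under which a family of non-isolated singularities is Whitney equisingular, and hence topologically trivial. We study the converse question, with no non-degeneracy hypothesis: how much analytic equisingularity does the topology force?

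**Theorem A.** *Let $\nu:(\mathbb C^d,0)\to(\mathbb C^{d+1},0)$ be an injective holomorphic germ. Then $\operatorname{rank}d\nu(0)\ge d-1$, and the image of $\nu$ is the total space of a $\mu$-constant family of irreducible plane curves. In particular, a reduced surface germ in $\mathbb C^3$ whose link is homeomorphic to $S^3$ is a Whitney equisingular family of plane branches.*

The last sentence follows from the rest, because such a surface has a smooth, bijective normalization [Mu, F2].

Lê's conjecture was recorded in 1982. See [KeM] for the question in arbitrary dimension and for the gap in an earlier approach of Némethi. It was proved for cyclic covers [LP], for surfaces containing a smooth curve [F2], and for reflection maps [Pe].

The strongest available result is due to Portilla Cuadrado [Po]: for $d=2$, a counterexample must have order $2$, $3$ or $4$. That paper also announces a separate article, obtained with ChatGPT, settling these three orders. To my knowledge that argument has not appeared. The proof below is independent of it and covers all orders, but I claim no priority for the statement when $d=2$. The result and the announcement in [Po] concern only $d=2$.

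For the second theorem, let $f:(\mathbb C^N,0)\to(\mathbb C,0)$ have a one-dimensional critical locus $\Sigma$. Let $\mu_i$ be the transversal Milnor numbers along its branches, and let $F$ be the Milnor fibre at $0$. Following Massey [M2], put
$$\beta(f)=\tilde b_{N-1}(F)-\tilde b_{N-2}(F)+\sum\mu_i .$$
This vanishes if $\Sigma$ is irreducible and the Betti numbers of the Milnor fibre are constant along $\Sigma$.

**Theorem B.** *If $\beta(f)=0$, then $\Sigma$ is smooth. For a general linear form $\ell$, the restrictions of $f$ to the fibres of $\ell$ form a $\mu$-constant family along $\Sigma$.*

This is Bobadilla's conjecture [F3], in Massey's formulation. Special cases were proved in [HM].

Call a holomorphic family $f_t(z)=f(t,z)$ with $f_t(0)=0$ *topologically trivial* if a homeomorphism germ of $(\mathbb C\times\mathbb C^N,0)$, preserving $t$ and the $t$-axis, carries $\mathbb C\times V(f_0)$ to $V(f)$.

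**Theorem C.** *A topologically trivial family of reduced hypersurfaces with $\dim\operatorname{Sing}V(f_0)\le1$ is equimultiple. In particular, every topologically trivial family of reduced surfaces in $\mathbb C^3$ is equimultiple.*

Fernández de Bobadilla and Pełka [FP] proved that $\mu$-constant families of isolated singularities are equimultiple, and we use their theorem. By the Iomdine–Lê–Massey formulas [M1] it extends to families with constant Lê numbers. However, topologically trivial families need not have constant Lê numbers [F1]. Counterexamples to Zariski's multiplicity question for pairs of germs have recently been announced [OAI].

Theorem A rests on the following inequality. We write $x_+=\max(x,0)$, lc for log canonical, and lct for the log canonical threshold.

**Theorem D.** *Let $C_t$ be a deformation of a reduced plane curve germ $C_0=\{f_0=0\}$. Suppose that for small $t\neq0$ the singular points $P_1,\dots,P_r$ of $C_t$ are unibranch, with $r\geq1$. Let $c_i$ be their log canonical thresholds, and put*
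$$c=\min c_i,\qquad \gamma=\mu(C_0)-\sum\mu(P_i).$$
*Assume $\operatorname{lct}(C_0)<c$. Then every monomial valuation $v$ with positive rational weights $(p,q)$ satisfies*
$$\frac{(c\,v(f_0)-p-q)_+^2}{pq}\le4\Big(1-c+c\gamma-c\sum_i\big(c_i^{-1}-1\big)\Big).\tag{1}$$
*The inequality is strict if the left side is positive and the $v$-initial form of $f_0$ has a factor of multiplicity greater than $1/c$.*

The idea of using Bogomolov-type inequalities with small boundary coefficients, and of measuring local terms by symmetric powers, comes from Langer [La] and Wahl [W]. What localizes the inequality here is a semicontinuity statement, Proposition 3.

Sections 2–5 prove Theorems D and A. Sections 6 and 7 are independent of them and prove Theorems B and C. We use three standard facts.

* A singular branch of multiplicity $a$ and first characteristic exponent $b$ has lct equal to $1/a+1/b$.
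* The lct is lower semicontinuous in families [DK].
* Let $E$ be the exceptional curve of the weighted blow-up $Y_v$, and let $\tilde C$ be the strict transform of a curve. Then $(Y_v,E+c\tilde C)$ is lc along $E$ exactly when all factors of the initial form have multiplicity at most $1/c$. This is adjunction and its inversion in the orbifold charts.

## 2. Orbifold symmetric differentials

Let $Y$ be a normal projective surface. Let $\Delta$ be a $\mathbb Q$-divisor with coefficients in $[0,1]$ such that $L=K_Y+\Delta$ is $\mathbb Q$-Cartier. Campana's sheaf $S^N(Y,\Delta)$ is the reflexive sheaf with basis
$$z^{-\lfloor\delta i\rfloor}\,dz^i\,dy^{N-i},\qquad 0\le i\le N,\tag{2}$$
wherever $Y$ is smooth and $\Delta=\delta\{z=0\}$ in local coordinates. Put
$$\mathcal F_n(Y,\Delta)=S^{2n}(Y,\Delta)\otimes\mathcal O(-nL).$$
The integer $n$ is always sufficiently divisible. For a topological space, $\chi$ denotes its Euler characteristic.

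Let $\pi:Z\to Y$ be a birational morphism of normal projective surfaces, and let $\mathcal G$ be torsion-free on $Z$. For $x\in Y$ put
$$\chi_x(\mathcal G)=\operatorname{length}\big((\pi_*\mathcal G)^{**}/\pi_*\mathcal G\big)_x+\operatorname{length}(R^1\pi_*\mathcal G)_x\ge0.$$
The Leray spectral sequence gives
$$\chi\big(Y,(\pi_*\mathcal G)^{**}\big)=\chi(Z,\mathcal G)+\sum_x\chi_x(\mathcal G).\tag{3}$$
Since $\mathcal G\mapsto(\pi_*\mathcal G)^{**}$ is left exact, $\chi_x$ is subadditive in short exact sequences of torsion-free sheaves.

**Lemma 1.** *Let $(Y,\Delta=B+cD)$ be lc, with $B,D$ reduced and $0<c<1$. Suppose that $B$ is the support of an effective Cartier divisor and that $Y\setminus B$ and $D\setminus B$ are smooth. Put $e=\chi(Y\setminus B)-c\chi(D\setminus B)$. Then*
$$\chi(\mathcal F_n)=\tfrac{n^3}{3}(L^2-4e)+O(n^2).$$

*Proof.* We have $c_1(S^N)=N^2L/2+O(N)$. So for $N=2n$, twisting by $-nL$ changes $\chi$ by $-N^3L^2/8+O(N^2)$. It therefore suffices to prove
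$$\chi(S^N)=\tfrac{N^3}{6}(L^2-e)+O(N^2).\tag{4}$$

First let $Y$ be smooth, $D$ smooth and $B+D$ simple normal crossing. Put $V=\Omega^1_Y(\log B)$ and $\kappa=(K_Y+B+D)\cdot D=-\chi(D\setminus B)$. By Riemann–Roch,
$$\chi(\operatorname{Sym}^NV)=\tfrac{N^3}{6}\big((K_Y+B)^2-\chi(Y\setminus B)\big)+O(N^2).$$
The quotient $S^N/\operatorname{Sym}^NV$ is filtered by line bundles on $D$ of degrees $(N-i)\kappa+(j-i)D^2$, for $0\le i\le N$ and $1\le j\le\lfloor ci\rfloor$. They contribute $\frac{N^3}6\big(c\kappa+(c^2-2c)D^2\big)+O(N^2)$. Adding the two expressions gives (4).

In general, take a log resolution $\pi:Z\to Y$ that is an isomorphism outside finitely many points of $B$. Put $E=\pi^{-1}(B)_{\rm red}$ and $\Delta_Z=E+c\tilde D$. Then $K_Z+\Delta_Z=\pi^*L+\Lambda$, with $\Lambda$ effective and exceptional. By the first case, $\mathcal G=S^N(Z,\Delta_Z)$ satisfies
$$\chi(\mathcal G)=\tfrac{N^3}6(L^2+\Lambda^2-e)+O(N^2).$$

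Let $x$ be a blown-up point and $h$ a local equation of the Cartier divisor supported on $B$. Near $\pi^{-1}(x)$, the form $\theta=dh/h$ is a nowhere vanishing section of $\Omega^1_Z(\log E)$. Let $\mathcal G_i\subset\mathcal G$ consist of the sections divisible by $\theta^{N-i}$. At points of $E\cap\tilde D$ we can take $h$ to be a power of $y$ and $\tilde D=\{z=0\}$. Hence
$$M_i:=\mathcal G_i/\mathcal G_{i-1}=\mathcal O\big(i(K_Z+E)+\lfloor ci\rfloor\tilde D\big).$$

Define $\mathcal G'\subset\mathcal G$ to be $\sum_i\mathcal G_i(-\lfloor i\Lambda\rfloor)$ near the exceptional curves, and $\mathcal G$ elsewhere. Its graded pieces $M_i(-\lfloor i\Lambda\rfloor)$ are periodic in $i$ near $\pi^{-1}(x)$, because a multiple of $L$ is Cartier. Thus $0\le\chi_x(\mathcal G')\le O(N)$. Moreover,
$$\chi(\mathcal G/\mathcal G')=\sum_i\chi\big(M_i|_{\lfloor i\Lambda\rfloor}\big)=\sum_i\big(\tfrac12i^2\Lambda^2+O(i)\big)=\tfrac{N^3}6\Lambda^2+O(N^2).$$
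Applying (3) to $\mathcal G'$ gives (4). ∎

**Lemma 2.** *If $(Y,\Delta)$ is lc and $L$ is ample, then $\chi(\mathcal F_n)\le O(n)$.*

*Proof.* Guenancia and Taji [GT, Theorem C] prove that the orbifold tangent sheaf of an lc pair, with rational boundary and $L$ nef and big, is $L$-semistable. So on a finite Galois cover $\rho:Y'\to Y$ adapted to $\Delta$, the rank two reflexive sheaf $\mathcal E$ generated by $dy$ and $z^{-\delta}dz$ is $\rho^*L$-semistable. By the restriction theorem, it is semistable on a general curve $C$ in a large multiple of $\rho^*L$. Hence $\operatorname{Sym}^{2n}\mathcal E\otimes(\det\mathcal E)^{-n}|_C$ is semistable of degree $0$ and rank $2n+1$.

Fix a Cartier divisor $A$ on $Y$. Pull back the sections of $\mathcal F_n(A)$ and filter them by their order $j$ of vanishing along $C$. The $j$-th quotient embeds in the sections of a semistable bundle on $C$ of rank $2n+1$ and slope $\rho^*A\cdot C-jC^2$. Therefore $h^0(\mathcal F_n(A))=O(n)$.

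The invariant pairing on $\operatorname{Sym}^{2n}\Omega^1\otimes\omega^{-n}$ and the basis (2) show that $\mathcal F_n^*\subset\mathcal F_n(\lceil\Delta\rceil)^{**}$. Serre duality now gives $h^2(\mathcal F_n)=O(n)$, and $\chi\le h^0+h^2$. ∎

**Proposition 3.** *Let $\mathcal Y\to T$ be a projective morphism from a normal threefold onto a smooth curve, smooth over $T\setminus\{0\}$, with reduced fibre $Y_0$. Let $\mathcal D$ be a reduced divisor without vertical components. Let $c\in(0,1)$ be rational with $1/c\notin\mathbb Z$, and suppose $(\mathcal Y,c\mathcal D+Y_0)$ is lc. Let $(Y_j,\Delta_j)$ be the normalized components of $Y_0$, with the boundaries given by adjunction. Then for very general $t$,*
$$\chi\big(\mathcal F_n(Y_t,cD_t)\big)\le\sum_j\chi\big(\mathcal F_n(Y_j,\Delta_j)\big)+O(n^2).$$

*Proof.* The central fibre is semi-log canonical [Ko, §2.1]. So at a general point of a curve $\Gamma\subset Y_0$ there are two possibilities.

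(a) $Y_0$ is smooth and $\mathcal D|_{Y_0}=k\Gamma$, where $k\geq 0$ and $kc\le1$. By our hypothesis on $c$, in fact $kc<1$.

(b) $\mathcal Y$ is $\{\xi\eta=t^l\}\times\mathbb C_y$, the divisor $\mathcal D$ is absent, and the double curve has coefficient $1$ on both branches.

Define a reflexive sheaf $S^N$ on $\mathcal Y$ by (2), using relative differentials on the locus where $\mathcal Y$ and $\mathcal D$ are smooth over $T$. Put $\mathcal H_n=S^{2n}(-n(K_{\mathcal Y/T}+c\mathcal D))$. This sheaf is flat over $T$ and restricts to $\mathcal F_n(Y_t,cD_t)$ for very general $t$. Its restriction to $Y_0$ is torsion-free. Let $\mathcal G_n$ be the direct sum of the push-forwards of the $\mathcal F_n(Y_j,\Delta_j)$ to $Y_0$.

*Step 1: $\mathcal H_n|_{Y_0}\subset\mathcal G_n$.* By reflexivity on the $Y_j$, it suffices to check this at general points of curves. In case (b), $S^N$ is the symmetric power of the free module on $d\xi/\xi$ and $dy$, so the assertion is clear. It is also clear in case (a) if $k=0$.

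In case (a) with $k\ge1$, let $\Gamma=\{t=z=0\}$. Write the equation of $\mathcal D$ as $F=\prod_{l=1}^k(z-z_l)$, where $z_l\to0$ as $t\to0$. Near a general point of $\Gamma$, the $z_l$ are holomorphic in $y$ and a root of $t$. Each difference $z_l-z_{l'}$ is a fractional power of $t$ times a unit. So the slopes $p_l=\partial_yz_l$ tend to $0$ and satisfy $|p_l-p_{l'}|\le C|z_l-z_{l'}|$.

Fix $y$ and $t\ne0$. Extend $z_l\mapsto p_l$ to a Lipschitz function $\lambda(z)$ on a fixed disc, with Lipschitz constant independent of $t$. Write a local section of $S^N$ as $\sum a_i\,dz^idy^{N-i}$, and define $b_i$ by the identity
$$\sum a_i(z)p^i=\sum b_i(z)(p-\lambda(z))^i$$
of polynomials in $p$. In the expansion in powers of $p-p_l$, the $i$-th coefficient is $O(|z-z_l|^{-ci})$, by (2). Since $\lambda-p_l=O(|z-z_l|)$, the same bound holds for $b_i$. Thus $m_i=\sup|F|^{ci}|b_i|$ is finite.

We claim that $m_i$ is bounded independently of $t$. Almost everywhere, $\bar\partial b_i=(i+1)b_{i+1}\bar\partial\lambda$, where $b_{N+1}=0$. Choose an integer $q\geq1$ with $qc\in\mathbb Z$, and put $h=F^{qci}b_i^q$. This function is bounded, it is uniformly bounded on the boundary circle, and
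$$|\bar\partial h|\le C\,m_i^{q-1}m_{i+1}|F|^{-c}.$$
Since $kc<1$, Hölder's inequality bounds the area integral $\int|F(z)|^{-c}|z-w|^{-1}$ uniformly in $t$ and $w$. Subtract from $h$ the Cauchy transform of $\bar\partial h$. The result is bounded and holomorphic off the $z_l$, hence holomorphic. The maximum principle gives
$$m_i^q\le C+C\,m_i^{q-1}m_{i+1}.$$
The claim follows by descending induction on $i$.

Now let $t\to0$. Since $|\lambda(z)|\le C|z|+o(1)$, expressing the $a_i$ through the $b_i$ gives $a_i|_{t=0}=O(|z|^{-kci})$. This is the required pole bound.

*Step 2: the quotient $\mathcal Q_n=\mathcal G_n/(\mathcal H_n|_{Y_0})$ has $\chi(\mathcal Q_n)\ge-O(n^2)$.* Apart from finitely many points, $\mathcal Q_n$ is supported on a reduced curve $W$ independent of $n$. Its length at each generic point of $W$ is $O(n)$. Indeed, in case (b) the length is $2n+1$. In case (a), $S^{2n}$ is free at the generic point of $\Gamma$, and comparing determinants gives the length
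$$\sum_i\big(\lfloor kci\rfloor-k\lfloor ci\rfloor\big)\le k(2n+1).$$

Let $I$ be the ideal of $W$. By (2), the graded algebra $\bigoplus_n\mathcal G_n$ is finitely generated at the generic points of $W$. So there is an ample $A$ such that $I(A)$ and all the $\mathcal G_n(nA)$ are generated by global sections at these points. The same then holds for
$$(I^j\mathcal Q_n/I^{j+1}\mathcal Q_n)\big((n+j)A\big).$$

A generically globally generated sheaf on $W$ of total generic rank $\varrho$ has $\chi\ge-C\varrho$. To see this, filter it, up to a finite-length cokernel, by at most $\varrho$ quotients of $\mathcal O_W$. In our case the ranks add up to $O(n)$, and $I^j\mathcal Q_n$ has finite length for some $j=O(n)$. Removing the twists therefore costs $O(n^2)$.

The two steps and the constancy of $\chi$ in a flat family prove the proposition. ∎

## 3. Proof of Theorem D

**Globalization.** By finite determinacy and Bertini's theorem, $C_0$ is the only singularity, located at a point $0$, of a projective plane curve $D_0$ of large degree. The curves of that degree give a versal deformation of $C_0$, so $C_t$ is induced by an analytic arc of such curves.

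The Zariski closure of this arc has a dense open subset over which the curves are equisingular. Choose an algebraic curve through $[D_0]$ meeting this subset, and normalize it. After shrinking, we get a family $\mathcal D\subset\mathbb P^2\times T$ whose fibres $D_t$, $t\ne0$, have exactly $r$ singular points, of the given topological types. We have $\chi(D_t)=\chi(D_0)-\gamma$.

Until the last step, let $c$ denote any rational number with $\operatorname{lct}(C_0)<c<\min c_i$ and $1/c\notin\mathbb Z$. Let $L$ be the class of $K_{\mathbb P^2}+cD_t$.

**The central fibre.** The pair $(\mathbb P^2\times T,\ c\mathcal D+\mathbb P^2\times0)$ is lc except at the singular point of $D_0$. Take its lc modification [OX, Theorem 1.1]. On this model, the strict transform of the boundary plus the reduced exceptional divisor is lc, and its log canonical class is relatively ample. By the negativity lemma, this class is the pull-back of the original one minus an effective $\mathbb Q$-Cartier divisor. The support of that divisor is the whole fibre over the non-lc point, and the modification is an isomorphism elsewhere.

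Make a base change and normalize, so that the central fibre becomes reduced. The pair remains lc [KM, 5.20], so Proposition 3 applies.

All components of the central fibre but one map to the point $0$. Their log canonical classes are ample, so Lemma 2 applies to them. The remaining normalized component is a birational model $\pi:H\to\mathbb P^2$, an isomorphism away from $0$. Its exceptional curves are exactly its double curves. Thus
$$\Delta_H=\pi^{-1}(0)_{\rm red}+c\tilde D_0,\qquad K_H+\Delta_H=\pi^*L-P,$$
where $P$ is effective and $\mathbb Q$-Cartier with support $\pi^{-1}(0)$. Proposition 3 and Lemmas 1 and 2 give
$$\chi(\mathcal F_n(\mathbb P^2,cD_t))\le\tfrac{n^3}3\Big(L^2+P^2-4\big[2-c(\chi(D_0)-1)\big]\Big)+O(n^2).\tag{5}$$

**The general fibre.** Let $P_i$ have multiplicity $a$ and first characteristic exponent $b$. Choose coordinates in which its Newton polygon joins $z^a$ to $y^b$. Blow up with weights $(1,\sigma_i)$ on $(y,z)$, where
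$$\sigma_i=\begin{cases}1/(1-ca)&\text{if }(1-ca)b/a>1,\\ b/a&\text{otherwise.}\end{cases}$$
The log discrepancy of this valuation is $A_i=1+\sigma_i-ca\sigma_i$.

In the first case the initial form is $z^a$, with $ca<1$. Also $A_i=2$, so $A_i^2/(4\sigma_i)=1-ca\le1-c/c_i$.

In the second case the initial form is an irreducible binomial raised to the power $\gcd(a,b)$, and $c\gcd(a,b)<1$. Also $A_i=(1+\sigma_i)(1-c/c_i)\le2$, so $A_i^2/(4\sigma_i)\le A_i/(2\sigma_i)\le1-c/c_i$.

So the blown-up surface is lc, with boundary the reduced exceptional divisor plus $c\tilde D_t$. Its log canonical class has square $L^2-\sum A_i^2/\sigma_i$. Lemma 1 and (3) give
$$\chi(\mathcal F_n(\mathbb P^2,cD_t))\ge\tfrac{n^3}3\Big(L^2-4\sum_i(1-c/c_i)-4\big[3-r-c(\chi(D_t)-r)\big]\Big)-O(n^2).$$
Comparing with (5), we obtain
$$-P^2\le4\Big(1-c+c\gamma-c\sum(c_i^{-1}-1)\Big).$$

**Conclusion.** Let $A(E)$ denote the log discrepancy of a divisor $E$ over the smooth point $0$. Since $(H,\Delta_H)$ is lc,
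$$\operatorname{ord}_EP\ge c\operatorname{ord}_Ef_0-A(E).\tag{6}$$
We may take $p,q$ to be coprime integers. Let $E_v\subset Y_v$ be the exceptional curve of the weighted blow-up, and fix a log resolution $Z$ of $(Y_v,E_v+\tilde C_0)$.

Pull $P$ back to a common resolution and push it down to $Z$. This does not increase $-P^2$. The resulting divisors are bounded, so we can pass to a limit as $c\to\min c_i$. We obtain an exceptional real divisor $R$ on $Z$. It satisfies (6) for all exceptional $E\subset Z$, and $-R^2$ is at most the right side of (1).

Let $E_v^*$ be the pull-back of $E_v$; it has square $-1/(pq)$. The decomposition $R=(\operatorname{ord}_{E_v}R)E_v^*+R'$ is orthogonal, and $R'^2\le0$. This proves (1).

If equality holds and the left side is positive, then $R=(c\,v(f_0)-p-q)E_v^*$. Then (6) says that $(Y_v,E_v+c\tilde C_0)$ is lc. So no factor of the initial form has multiplicity greater than $1/c$. ∎

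## 4. Theorem A for surfaces

Suppose $\nu:(\mathbb C^2,0)\to(\mathbb C^3,0)$ is injective and the minimal order $o$ of its components is at least $2$. We derive a contradiction, using general plane sections as in [F2, Po].

### 4.1. Plane sections

The map $\nu$ is the normalization of its image $X$. The singular locus of $X$ is a curve, since otherwise $X$ would be normal and $\nu$ an embedding.

Let $t$ be a general linear form and put $g=t\circ\nu$. Then $g$ is reduced of order $o$. The curve $C_0=X\cap\{t=0\}$ is reduced. Its multiplicity $m$ is the minimum of the intersection numbers $(g\cdot\ell\circ\nu)$ over linear forms $\ell$.

The map $\nu$ sends the Milnor fibre of $g$ homeomorphically onto the nearby section $C_t$. So all singular points of $C_t$ are unibranch, and $\gamma=1-\chi(C_t)=\mu(g)$.

Let $c$ be the smallest lct of these points, and let $e$ be the number of points attaining it. One of them lies on a branch $C$ of $\operatorname{Sing}X$. Put $\tilde C=\nu^{-1}(C)$. The transversal type is constant along $C\setminus\{0\}$, so
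$$e\ge(t\cdot C)=(g\cdot\tilde C)\ge o.$$

We check that $\operatorname{lct}(C_0)<c$. Otherwise the multiplier ideal of $cC_0$ contains the maximal ideal of the plane $\{t=0\}$. The multiplier ideal of $cX$ vanishes along $C$. By the restriction theorem [Laz, 9.5.1], $\mathcal O_C/(t)$ would then have length one, contradicting $(t\cdot C)\ge2$.

Theorem D therefore applies. For every monomial valuation $v$,
$$\frac{(c\,v(f_0)-p-q)_+^2}{pq}\le4\big(c\gamma-(e-1)(1-c)\big).\tag{7}$$
For $p=q=1$ the left side is $(cm-2)_+^2$.

The next lemma sharpens the estimate $2\delta(g)\le(1-1/o)m$ of [Po].

**Lemma 4.** $\gamma+o-1\le(1-1/o)m$.

*Proof.* Write $g=g_0+\lambda h$, where $g_0,h$ are pull-backs of general linear forms, and treat $\lambda$ as transcendental over $\mathbb C$. In general coordinates $(s,u)$, let $s_1,\dots,s_o$ be the Puiseux roots of $g$, with coefficients in $\overline{\mathbb C(\lambda)}$. By Teissier's formula and the definition of $m$,
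$$\gamma+o-1=\sum_i\operatorname{ord}\partial_sg(s_i),\qquad m=\sum_i\operatorname{ord}h(s_i).$$
Differentiating $g(s_i,u)=0$ with respect to $\lambda$ gives $h(s_i)=-\partial_sg(s_i)\,\partial_\lambda s_i$.

Let $\epsilon=\operatorname{ord}\partial_\lambda s_i$. Then $s_i=\sigma(u)+\xi u^\epsilon+\cdots$, where $\sigma$ has complex coefficients and $\xi\notin\mathbb C$. The lowest coefficient in $u$ of $g(\sigma+\Xi u^\epsilon,u)$ has the form $G(\Xi)+\lambda H(\Xi)$, with $G,H\in\mathbb C[\Xi]$ not both zero. It vanishes at $\xi$.

This root is simple. Otherwise differentiation in $\lambda$ would give $H(\xi)=0$, hence also $G(\xi)=0$, which is impossible for $\xi\notin\mathbb C$. So $\operatorname{ord}(s_i-s_j)\le\epsilon$ for all $j\ne i$, and $\operatorname{ord}\partial_sg(s_i)\le(o-1)\epsilon$. Hence $\operatorname{ord}h(s_i)\ge\frac o{o-1}\operatorname{ord}\partial_sg(s_i)$. Sum over $i$. ∎

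Put $\tau=cm$. By (7), Lemma 4 and $e\ge o$,
$$(\tau-2)_+^2\le4(o-1)(\tau/o-1).$$
So $\tau\ge o\ge2$, and $\tau^2-4(2-1/o)\tau+4o\le0$. This requires $(2-1/o)^2\ge o$, which fails for every $o\ge3$. Hence $o=2$.

### 4.2. Order two: numerical restrictions

Put $k=\gamma+1\ge2$, so that $g$ is of type $A_{k-1}$. Lemma 4 gives $m\ge2k$. By (7) we have $ck\ge1$ and
$$4(ck-1)^2\le(cm-2)^2\le4(ck-1)-4(e-2)(1-c).\tag{8}$$

Suppose $e\ge3$. Then $(e-2)(1-c)\le(ck-1)(2-ck)\le1/4$. The only singular branch with lct at least $3/4$ is the ordinary cusp. So $c=5/6$, $e=3$, $k=2$, and the singular points of $C_t$ are exactly three ordinary cusps. Then $\mu(C_0)=7<9\le(m-1)^2$, which is impossible. Hence $e=2$.

Let $a$ be the transversal multiplicity of $X$ along $C$. We claim that
$$2k\le m<3k,\qquad a>\frac{m-k}2\ge\frac k2.\tag{9}$$
By (8), the quadratic $Q(x)=4(xk-1)-(xm-2)^2$ is non-negative at $c$. Its discriminant is therefore non-negative, which gives $k/m\ge\sqrt2-1>1/3$. At $x=2/(m-k)$, the function $Q$ is decreasing and has value $-4(m-2k)^2/(m-k)^2\le0$. So $1/a<c\le2/(m-k)$. This proves (9).

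### 4.3. Order two: leading terms

Since $(g\cdot\tilde C)=2$, the curve $\tilde C$ is smooth. The Morse lemma with a parameter gives coordinates with
$$g=s^2-u^k,\qquad\tilde C=\{u=0\}.$$
Give $s$ weight $k$ and $u$ weight $2$. Let $U$ be the two-dimensional space of linear forms vanishing on the tangent line of $C$, pulled back by $\nu$. It is complementary to $t$, and each $\varphi\in U$ satisfies $\varphi(s,0)=O(s^3)$.

Consider the small discs
$$\sigma_\varepsilon(u)=\big(\varepsilon^k\sqrt{1+u^k},\ \varepsilon^2u\big).$$
For $\varepsilon\neq0$, the map $\nu\circ\sigma_\varepsilon$ parametrizes the section $t=\varepsilon^{2k}$ near a point of $C$. So $\varphi\circ\sigma_\varepsilon-\varphi(\sigma_\varepsilon(0))$ vanishes to order at least $a$ at $u=0$.

Let $\varphi\in U$ have weighted order $w<3k$. Its initial form is a combination of
$$s^2u^{(w-2k)/2},\qquad su^{(w-k)/2},\qquad u^{w/2},$$
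in which only positive integer powers of $u$ occur. Divide by $\varepsilon^w$ and let $\varepsilon\to0$. It follows that every exponent of $u$ that occurs is at least $a$. By (9), the first monomial never occurs, and the second does not occur if $w\le m$.

We have $(g\cdot\varphi)\ge w$, with equality when the initial form is $u^{w/2}$. Hence the least weighted order on $U$ is at most $m$, the corresponding initial forms are powers of $u$, and this least order equals $m$.

Write $m=2b$. Choose a basis $y,z$ of $U$ such that $y$ has initial form $u^b$ and $z$ has larger weighted order. Let $\omega$ be the minimum of $3k$ and the weighted order of $z$, and let $\bar z$ be the part of $z$ of weight $\omega$. Put
$$\zeta(u)=\bar z\big(\sqrt{1+u^k},u\big).$$

**Claim.** *If $j$ is the least exponent occurring in $\zeta$ that is not divisible by $b$, then*
$$c\ge\min(2/b,\ 1/b+1/j).\tag{10}$$

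Indeed, the discs $(\varepsilon^{-m}y,\varepsilon^{-\omega}z)\circ\sigma_\varepsilon$ form a holomorphic family with limit $(u^b,\zeta(u))$. Their image cycles are defined by a holomorphic family of polynomials $G_\varepsilon$, monic of degree $b$ in $z$. For $\varepsilon\ne0$, the lct of $G_\varepsilon$ at the centre of the disc is $c$. After subtracting a series in $y$ from $z$, the polynomial $G_0$ has weighted initial form $(z^{b/l}-\alpha y^{j/l})^l$, where $\alpha\ne0$ and $l=\gcd(b,j)\le b/2$. This form has lct $\min(1/l,\ 1/b+1/j)$. Semicontinuity gives (10).

The equation $f_0$ of $C_0$ is a Weierstrass polynomial of degree $m$ in $z$, whose roots have order at least $\omega/m$ in $y$. For the weights $(m,\omega)$ we therefore have $v(f_0)=m\omega$. Put $c_0=1/m+1/\omega$. Then $c_0<1/k\le c$, and (7) reads
$$m\omega(c-c_0)^2\le4(ck-1).\tag{11}$$

*Case $\omega<3k$.* The series $\zeta$ has order $(\omega-k)/2$ or $\omega/2$. Neither is divisible by $b$, because
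$$0<(\omega-k)/2<b<\omega/2<2b.$$
So (10) gives $c\ge2c_0$. Then (11) gives $m\omega c^2/4\le4(ck-1)\le c^2k^2$. This contradicts $\omega>m\ge2k$.

*Case $\omega=3k$.* The right side of (11) minus the left side equals
$$\frac{8(2k-m)}{3m}-3km\Big(c-c_0-\frac2{3m}\Big)^2.$$
Hence $m=2k$ and $c=7/(6k)$, and equality holds in (11), so also in (1). Write
$$\bar z=s(\alpha_0s^2+\alpha_2u^k)+u^{k/2}(\alpha_1s^2+\alpha_3u^k),$$
where the second summand is absent if $k$ is odd. If that summand were non-zero, then (10), with $b=k$ and $j\le3k/2$, would give $c\ge5/(3k)$. So it vanishes.

On $g=0$ we then have $\bar z^2=\alpha u^{3k}$, where $\alpha=(\alpha_0+\alpha_2)^2$. The initial form of $f_0$ is therefore $(z^2-\alpha y^3)^k$. It has a factor of multiplicity at least $k>1/c$. This contradicts the strictness assertion of Theorem D.

Hence $d\nu(0)\ne0$. ∎

## 5. Theorem A in all dimensions

**Rank at least $d-1$ implies equisingularity.** In suitable coordinates, $\nu(x,u)=(x,\nu_x(u))$ with $x\in\mathbb C^{d-1}$. The image of each $\nu_x$ is a plane curve homeomorphic to a disc, so the sum of its Milnor numbers is constant. Suppose the central curve is singular. By the non-splitting theorem of Gabrielov, Lazzeri and Lê [Lê], each fibre then has exactly one singular point.

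The family is thus $\mu$-constant. For plane curves this implies Whitney equisingularity and constant multiplicity $m$. The ramification locus projects bijectively to the $x$-space, so we may take it to be $\{u=0\}$. Then
$$\partial_u\nu=u^{m-1}\,(0,w(x,u)),\qquad w(x,0)\ne0.\tag{12}$$

**The rank bound.** The case $d=1$ is trivial and $d=2$ is Section 4. Let $d\ge3$ and argue by induction. If $\nu$ has positive rank at a point, write it there as $(x_1,\nu_{x_1})$. The induction hypothesis applied to a slice shows that the rank is at least $d-1$.

It remains to exclude $d\nu(0)=0$. The map $\nu$ is locally constant on its rank zero locus, so this locus is just the origin. At every other ramification point (12) holds.

The degeneracy locus of a $(d+1)\times d$ matrix is empty or has codimension at most two. So $\nu$ does ramify away from $0$, and its ramification locus is a reduced hypersurface $\{h=0\}$, smooth off $0$. As $d\ge3$, it is irreducible. So the number $m$ in (12) is the same at all its points other than $0$.

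Let $R$ be the complex space $\{h^{m-1}=0\}$. By (12), locally on $R\setminus\{0\}$ there is a unique section $\xi$ of $T_{\mathbb C^d}|_R$ with $\xi(h)=1$ and $\xi(\nu)=0$, namely $\partial_u/\partial_uh$. These sections glue. Since $R$ is Cohen–Macaulay of dimension at least two, $\xi$ extends across $0$ and satisfies the same equations there.

Lift $\xi$ to a vector field on $(\mathbb C^d,0)$. It is non-zero at $0$, so we can complete it to a frame $\xi,\eta_2,\dots,\eta_d$. The matrix
$$\big(\xi(\nu)/h^{m-1},\ \eta_2(\nu),\dots,\eta_d(\nu)\big)$$
is holomorphic. By (12) it has rank $d$ away from $0$. By the codimension bound it also has rank $d$ at $0$. So $\operatorname{rank}d\nu(0)\ge d-1$, a contradiction. ∎

## 6. Proof of Theorem B

The argument is modelled on Kawamata's normality theorem for minimal lc centres and its Hodge-theoretic analogue by Schnell and Yang [SY].

**The vanishing cycles.** Up to a shift, the vanishing cycle complex of $f$ is a perverse sheaf $\mathcal P$ on $\Sigma$. So $\tilde H^*(F;\mathbb Q)$ lies in degrees $N-2$ and $N-1$. Moreover, $\tilde H^{N-2}(F;\mathbb Q)$ injects into $\bigoplus_i\mathbb Q^{\mu_i}$, compatibly with the Milnor monodromy. Thus $\beta(f)=0$ means that $\tilde H^{N-1}(F;\mathbb Q)=0$ and this injection is an isomorphism.

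By A'Campo [AC], the monodromy has Lefschetz number zero at every critical point. So its trace is $(-1)^{N-1}$ on each $\mathbb Q^{\mu_i}$, and also on their direct sum. Hence $\Sigma$ is irreducible. Its normalization $\rho:\mathbb D\to\Sigma$ is a homeomorphism from a disc, and $\mathcal P=\mathbb Q_\Sigma^{\mu_1}[1]$. In particular, $\mathcal P$ has no composition factor supported at $0$.

**A cyclic Hodge piece.** Let $\mathcal B=\bigoplus_{j\ge0}\mathcal O\,\partial_t^j\delta$ be the direct image of $\mathcal O$ under the graph embedding of $f$. It carries the filtration $F_p\mathcal B=\bigoplus_{j\le p}\mathcal O\,\partial_t^j\delta$ and the Kashiwara–Malgrange filtration $V$. We have $\delta\in V^{>0}$ and $\partial_tV^1\subset V^0$. The $\mathcal D$-module of vanishing cycles is $\bigoplus_{0\le\alpha<1}\operatorname{Gr}_V^\alpha\mathcal B$. On each summand, its Hodge filtration is the one induced by $F$, up to a shift [S1]. We work with stalks at $0$.

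Let $p$ be minimal such that $F_p\operatorname{Gr}_V^\alpha\ne0$ for some $\alpha\in[0,1)$. If $j<p$ and $F_j\mathcal B\subset V^0$, then $F_j\mathcal B\subset V^1$, and so $F_{j+1}\mathcal B\subset V^0$. By induction,
$$F_{p-1}\mathcal B\subset V^1,\qquad F_p\mathcal B\subset V^0.$$
Take the least $\alpha\ge0$ with $F_p\operatorname{Gr}_V^\alpha\ne0$. Then $F_p\mathcal B\subset V^\alpha$. So the lowest Hodge piece $F_p\operatorname{Gr}_V^\alpha$ is a non-zero quotient of $F_p\mathcal B/F_{p-1}\mathcal B\cong\mathcal O$.

**Smoothness of $\Sigma$.** The weight-graded pieces of the vanishing cycles are polarizable Hodge modules. By the first step they have strict support $\Sigma$ and trivial local systems. By Saito's structure theorem [S2, Theorem 3.21], each is the direct image under $\rho$ of a variation of Hodge structure on $\mathbb D$. This is compatible with the semisimple part of the Milnor monodromy.

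Filtered direct images under finite maps are strict [S1]. So the lowest Hodge piece of each non-zero eigenspace is $\rho_*(\omega_{\mathbb D}\otimes\mathcal V)$, for a non-zero vector bundle $\mathcal V$ on $\mathbb D$.

Filter $F_p\operatorname{Gr}_V^\alpha$ by weight. Its top non-zero quotient is a cyclic $\mathcal O$-module, and it is a direct sum of copies of $\rho_*\mathcal O_{\mathbb D}$. Hence $\rho_*\mathcal O_{\mathbb D}$ is cyclic. The minimal number of generators of this module is the multiplicity of $\Sigma$, so $\Sigma$ is smooth.

**Constancy of $\mu$.** Let $\Gamma$ be the relative polar curve of $(f,\ell)$. Since $(\Sigma\cdot\ell)=1$, the standard formulas for Lê numbers [M1] read
$$\tilde b_{N-1}(F)-\tilde b_{N-2}(F)=(\Gamma\cdot\partial_\ell f)-\mu_1,\qquad\mu(f|_{\ell=0})=(\Gamma\cdot\ell)+\mu_1.$$
The first formula shows that $\Gamma$ is empty. The second then gives $\mu(f|_{\ell=0})=\mu_1$. ∎

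## 7. Proof of Theorem C

Let $\Phi$ be a trivializing homeomorphism. We may assume it is the identity for $t=0$, so that it preserves oriented meridians. The Milnor fibre of a reduced germ is homotopy equivalent to the infinite cyclic cover of the local complement defined by these meridians. So $\Phi$ preserves the homology of the Milnor fibres of the $f_t$ at all points of $V(f)$. By [AC] it preserves singular points.

If $V(f_0)$ is smooth there is nothing to prove. If it has an isolated singularity, apply [FP]. Otherwise put $\Sigma_t=\operatorname{Sing}V(f_t)$. The analytic set $\Sigma=\bigcup_t\{t\}\times\Sigma_t$ equals $\Phi(\mathbb C\times\Sigma_0)$. Write $T$ for the $t$-axis. We shall add a term of high order to $f$ and obtain a $\mu$-constant family of isolated singularities.

*Step 1: structure off $T$.* Let $x=(t_0,z_0)\in\Sigma\setminus T$. The germ of $V(f_{t_0})$ at $z_0$ corresponds under $\Phi$ to that of $V(f_0)$ at a general point of a branch of $\Sigma_0$. So $\beta(f_{t_0})=0$ at $z_0$. By Theorem B, $\Sigma_{t_0}$ is smooth there, and a general slice $\ell=\ell(z_0)$ has the generic transversal Milnor number.

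The map $(t,\ell):\Sigma\to\mathbb C^2$ is finite and open near $x$. So every nearby slice contains a point of $\Sigma$, with at least that Milnor number. By conservation of the Milnor number, this is the only critical point of the slice.

Hence $\Sigma$ is smooth near $x$, and $f$ is a two-parameter $\mu$-constant family along it. By Lê–Saito [LS], Thom's $a_f$ condition holds along $\Sigma\setminus T$.

*Step 2: $\{d_zf=0\}=\Sigma$.* By Step 1, the closure of $\{d_zf=0\}\setminus V(f)$ meets $\{t=0\}$ at most at the origin. So each $f_t$ has finitely many critical points off $V(f_t)$. Let $\mu'$ be the sum of their Milnor numbers.

Choose a Milnor ball $B$ for $f_0$, then a small $\eta>0$, and then a small $t$. The tube $B\cap\{|f_t|\le\eta\}$ is contractible, as it is for $t=0$. By the $a_f$ condition, the non-zero fibres in this tube are transverse to $\partial B$. Additivity of the Euler characteristic gives
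$$1=\chi(V(f_t)\cap B)+(-1)^N\mu'.$$
For $t\neq0$, the space $V(f_t)\cap B$ is the Milnor fibre of the function $t$ on $V(f)$. It is acyclic by topological triviality. So $\mu'=0$.

*Step 3: a function adapted to $\Sigma$.* Each irreducible component of $\Sigma$ is the image under $\Phi$ of $\mathbb C$ times a branch of $\Sigma_0$. It is therefore a topological manifold, and its normalization $S_i$ is bijective and smooth [Mu].

The function $t$ on $S_i$ has acyclic Milnor fibre, so it is a coordinate. The preimage of $T$ is a section. Choose coordinates $(t,s)$ on $S_i$ in which this section is $\{s=0\}$.

By Step 1, the conductor of $\mathcal O_\Sigma\subset\bigoplus\mathcal O_{S_i}$ vanishes only where $s=0$. So for large $K$ there is a holomorphic germ $g(t,z)$ that restricts to $s^K$ on every $S_i$. Its zero set on $\Sigma$ is $T$, and its restriction to $\Sigma_t\setminus\{0\}$ has no critical point.

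*Step 4: the perturbation.* Let $Z$ be the closure of
$$\{(t,z,\lambda):\ d_zf+\lambda\,d_zg=0,\ \lambda\ne0\}.$$
By Step 2, $Z\cap\{\lambda=0\}$ lies in $\Sigma$. At a point of $\Sigma\setminus T$, every limit direction of $d_zf$ annihilates the tangent line of $\Sigma_t$, whereas $d_zg$ does not. So $Z\cap\{\lambda=0\}$ lies in $T$, where $g$ vanishes. By the Nullstellensatz, there is an $M_0$ with $|g|^{M_0}\le|\lambda|$ on $Z$ near the origin.

Take $M>\max(M_0+1,\operatorname{ord}f_0)$ and put $F_t=f_t+g_t^M$. A critical point of $F_t$ with $g\ne0$ would give a point of $Z$ with $\lambda=Mg^{M-1}$. Near the origin this contradicts $|g|^{M_0}\le|\lambda|$. A critical point with $g=0$ lies in $\Sigma\cap\{g=0\}=T$.

Thus the origin is the only critical point of each $F_t$ in a fixed neighbourhood, and the family $F_t$ is $\mu$-constant. By [FP], $\operatorname{ord}F_t$ is constant. Since $M>\operatorname{ord}f_0\geq\operatorname{ord}f_t$, we have $\operatorname{ord}F_t=\operatorname{ord}f_t$. ∎
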